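# The full range of polynomial blow-up rates for the energy-critical wave equation in all dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

For every $d\ge4$ and every $\nu>0$, we construct a solution of the focusing, energy-critical wave equation on $\mathbb R^d$ which blows up at $x=t=0$ by concentrating one ground state at the length scale $t^{1+\nu}$. This was known for $\nu>1$ when $d=4$ and for $\nu\ge3$ when $d=5$. For $d\ge6$, the bubble is steered by the pressure of high-frequency radiation. Our solutions are radial unless $d=6$, and this exception is necessary: in dimension $6$, every radial one-bubble blow-up has scale $t^{1+o(1)}$.

Key words: nonlinear wave equation, energy-critical, focusing, Type II blow-up, bubble, blow-up rate

## 1. Introduction

This paper concerns the equation
$$\partial_{tt}u-\Delta u=f(u),\qquad f(u)=|u|^{p-1}u,\quad p=\frac{d+2}{d-2},\quad x\in\mathbb R^d, \tag{NLW}$$
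for $\vec u=(u,\partial_tu)$ in $\mathcal H=\dot H^1\times L^2$. It conserves the energy
$$E(\vec u)=\int\frac12|\nabla_{t,x}u|^2-\frac{|u|^{p+1}}{p+1}\,dx,$$
and it has the stationary solutions
$$W_\lambda=\lambda^{-\frac{d-2}2}W(\cdot/\lambda),\qquad W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}2}.$$
A blow-up is of Type II if $\vec u$ stays bounded in $\mathcal H$. By soliton resolution (see [JL] and the references there), a radial Type II blow-up at $t=0$ consists of a fixed element of $\mathcal H$ and of bubbles $\pm W_{\lambda_j(t)}$ with $\lambda_j=o(t)$. We consider one bubble:
$$\|\vec u(t)-\vec W_{\lambda(t)}-\vec u^{\,*}\|_{\mathcal H}\to0,\qquad \lambda(t)/t\to0\qquad(t\to0^+). \tag{1.1}$$
Here $\vec W_\lambda=(W_\lambda,0)$, $\vec u^{\,*}\in\mathcal H$, and $\lambda$ is continuous. Our $\lambda$ is a length, the inverse of the parameter in [KST, S]. The power laws compatible with (1.1) are $\lambda=t^{1+\nu}$, $\nu>0$.

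For $d=3$, all of them occur, by Krieger–Schlag–Tataru [KST] and Krieger–Schlag [KS]. For $d=5$, Jendrej [J] obtained $\nu=3$ and $\nu>8$. The closest work is that of Samuelian [S, Chapter 2], who reached $\nu>1$ for $d=4$ and $\nu>3$ for $d=5$. He expected $\nu>0$ for $d=4$, and left finite-time blow-up for $d\ge6$ open. Hillairet–Raphaël [HR] constructed a nearly self-similar blow-up for $d=4$ and conjectured finite-time Type II blow-up in higher dimensions, while [W] suggests that none may exist for $d\ge6$. To our knowledge, no example with $d\ge 6$ was known.

Our main results are the following.

**Theorem 1.1 (Every rate in every dimension).** *Let $d\ge4$, $\nu>0$ and $\eta>0$. There are $t_0>0$ and a solution $\vec u\in C((0,t_0],\mathcal H)$ of (NLW) which satisfies (1.1) with $\lambda(t)=t^{1+\nu}$, as well as $\|\vec u(t)-\vec W_{\lambda(t)}\|_{\mathcal H}\le\eta$ on $(0,t_0]$. It is radial if $d\ne6$, and even in $x$ if $d=6$.*

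**Theorem 1.2 (Rigidity in dimension 6).** *If $d=6$ and a radial solution satisfies (1.1), then $\log\lambda(t)/\log t\to1$ as $t\to0^+$.*

Together with [KS], this determines the power laws completely.

**Corollary 1.3.** *Let $d\ge3$ and $\nu>0$. A solution satisfying (1.1) with $\lambda=t^{1+\nu}$ always exists. A radial one exists if and only if $d\neq6$.*

We work in the energy space, and do not recover the additional regularity and positivity which [S] obtains in its range of $\nu$. We also do not decide whether radial blow-up with scale $t^{1+o(1)}$ occurs for $d=6$.

The proof of Theorem 1.1 (Sections 3–8) uses no high-order approximate solution. We solve the equation away from the singular time, and send in a wave which gives $\lambda$ the required acceleration. For $d\le5$, a slowly varying wave does this through a linear effect. For $d\ge6$, such a wave would have infinite energy. We use instead short pulses of frequency about $1/\lambda$, whose quadratic effect is a pressure on the bubble. This pressure has the right sign for suitable radial waves if $d\ge7$, and for quadrupole waves if $d=6$. In Section 9, we prove that for radial waves in dimension $6$ it has the wrong sign at every frequency. Section 10 deduces Theorem 1.2.

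Several ingredients are borrowed.

- Steering a bubble by prescribed radiation is the idea of [J]. Bounding its speed by energy and virial estimates is in the spirit of [JLR].
- The compactness and shooting scheme goes back to [M, CMM], and the extension from the light cone to [KST].
- Morawetz estimates around bubbles appear in [RS, HK].
- The pressure coefficient is, up to a constant, Wigner's time delay.
- Section 9 combines hypervirial recursions with positivity, as in [HHK].

For a different obstruction to bubbling, for wave maps with regular radiation, see [JYZ].

## 2. Preliminaries

**Notation.** We write $\|\cdot\|$ for the $L^2$ norm, $\langle a,b\rangle=\int ab$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. Local energy norms are $\|(g,v)\|^2_{\mathcal H(\Omega)}=\int_\Omega|\nabla g|^2+|x|^{-2}g^2+v^2$. The smooth radial cutoff $\chi$ equals $1$ for $r\le1$ and $0$ for $r\ge2$. All functions are even in space. We set
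$$\Lambda=\tfrac{d-2}2+y\cdot\nabla,\quad\Lambda_0=\Lambda+1,\quad V=f'(W),\quad V_\lambda=f'(W_\lambda),\quad L=-\Delta-V,$$
$$U=f''(W)\Lambda W,\qquad N(g)=f(W+g)-f(W)-Vg.$$
The function $N_\lambda$ is defined in the same way around $W_\lambda$.

We use the standard Cauchy theory [KM, BCLPZ]. The equation is locally well-posed in $\mathcal H$, with finite speed of propagation. Small data give global solutions which stay small. Data within a fixed small distance of a compact set have a uniform time of existence and uniform Strichartz bounds, so weak limits of such solutions are solutions. The multiplier identities below are justified by regularizing the data.

On even functions of $\dot H^1$, the kernel of $L$ is spanned by $\Lambda W$. There is one negative eigenvalue $-\kappa^2$, with a radial, exponentially decaying eigenfunction $Y$, $\|Y\|=1$ (see [R, JL]). There is no positive eigenvalue [Ka]. Fix a radial $Z\in C_c^\infty$ with $\langle Z,\Lambda W\rangle=1$ and $\langle Z,Y\rangle=0$. For small $g\perp Z$, these facts give the usual coercivity:
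$$\mathcal K:=E(W+g,v)-E(\vec W)\ge\tfrac12\|v\|^2+c\|\nabla g\|^2-C\langle g,Y\rangle^2. \tag{2.1}$$

Suppose that $\partial_{tt}w-\Delta w=f(w)+\mathcal F$, with $\vec w$ close to the family $\vec W_\lambda$. By the implicit function theorem we can write, with $y=x/\lambda$ and $ds=dt/\lambda$,
$$w=\lambda^{-\frac{d-2}2}(W+g)(y),\quad\partial_tw=\lambda^{-\frac d2}v(y),\quad\mathcal F=\lambda^{-\frac{d+2}2}G(y),\quad\langle g,Z\rangle=0.$$
With $\ell=d\lambda/dt$, one has
$$g_s=v+\ell\Lambda(W+g),\qquad v_s=-Lg+N(g)+G+\ell\Lambda_0v,\qquad\mathcal K_s=\langle G,v\rangle. \tag{2.2}$$
Pairing the first equation with $Z$ gives $|\ell|\lesssim|\langle v,Z\rangle|$.

**Lemma 2.1 (Extension from the cone).** *Let $u$ solve (NLW) on each interval of a finite subdivision of $[t_1,t_2]$, with jumps of $\vec u$ vanishing in $|x|<t$. Let $\eta$ be small, and assume that a continuous $\lambda$ satisfies*
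$$\lambda(t)\le\eta t,\qquad\|\vec u(t)-\vec W_{\lambda(t)}\|_{\mathcal H(|x|<t)}\le\eta.$$
*Take data at $t_2$ which equal $\vec u(t_2)$ in $|x|<t_2$ and lie within $\eta$ of $\vec W_{\lambda(t_2)}$. Their evolution exists on $[t_1,t_2]$, equals $u$ in $|x|<t$, and stays within $C\eta$ of $\vec W_{\lambda(t)}$.*

*Proof.* As long as the new solution $\vec W_\lambda+(g,v)$ exists, it equals $u$ in the cone by finite speed of propagation. By Hardy's inequality, $\int V_\lambda g^2\lesssim\eta^2+\eta^2\|\nabla g\|^2$. While $(g,v)$ is small, conservation of energy gives
$$(1-o(1))\|(g,v)\|_{\mathcal H}^2\le C\eta^2+\int V_\lambda g^2.$$
A continuity argument yields the bound, and the Cauchy theory continues the solution to $t_1$. ∎

## 3. A local energy estimate around the bubble

In this section $d\ge6$. We bound the remainder in $L^2$ in time, using a Morawetz multiplier and a compactness argument. Since $p\le2$,
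$$|N(g+h)-N(g)|\lesssim|h|\min\{(|g|+|h|)^{p-1},\,W^{p-2}(|g|+|h|)\}. \tag{3.1}$$
Set
$$M=\|\Lambda W\|^2,\quad\beta=-\langle v,\Lambda W\rangle/M,\quad\dot g=v+\beta\Lambda W,\quad m=\ell-\beta,\quad\vec g=(g,\dot g).$$
Then $\dot g\perp\Lambda W$, and (2.2) becomes
$$g_s=\dot g+m\Lambda W+\ell\Lambda g,\qquad\dot g_s=-Lg+N(g)+G_1+\ell\Lambda_0\dot g, \tag{3.2}$$
$$M\beta_s=-\langle N(g)+G,\Lambda W\rangle+\ell\langle v,\Lambda_0\Lambda W\rangle, \tag{3.3}$$
where $G_1=G+\beta_s\Lambda W-\ell\beta\Lambda_0\Lambda W$. As $\Lambda_0$ is antisymmetric, $v$ may be replaced by $\dot g$ in (3.3).

For $A\ge1$, define
$$\rho_A=\langle y/A\rangle^{-1-1/d},\qquad\rho=\rho_1,\qquad\|\vec g\|_A^2=\int\rho_A(|\nabla g|^2+|\dot g|^2).$$
By Hardy's inequality, $\|\vec g\|_A^2$ controls $\int\rho_A|g|^2/|y|^2$ uniformly in $A$. Note that $W/\sqrt\rho\in L^2$, and that $|m|\lesssim\|\vec g\|_1$ by (3.2).

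**Lemma 3.1 (Compact terms).** *For each $\gamma>0$ there is $A\ge1$ such that, for all $k\in\mathbb R$, $m\in\mathbb C$ and complex $\vec g\in\mathcal H$ with $g\perp Z$ and $\dot g\perp\Lambda W$,*
$$\|\langle y\rangle^{-2}g\|^2+|m|^2\le\gamma\|\vec g\|_A^2+A\|ikg-\dot g-m\Lambda W\|^2_{L^2(|y|<A)}+A\|ik\dot g+Lg\|^2_{H^{-1}(|y|<A)}.$$

*Proof.* Otherwise take counterexamples with $A=n$ and left side equal to $1$. Along a subsequence, $m_n\to m$, and $\vec g_n$ converges weakly on bounded sets to some $\vec g\in\mathcal H$. The bound on $\|\vec g_n\|_1$ controls the tails. Hence $\langle y\rangle^{-2}g_n$ converges strongly, and both orthogonality conditions pass to the limit. It suffices to show that $g=0$ and $m=0$.

If $|k_n|\to\infty$, the two residuals give $g_n\to0$ in $L^2_{loc}$ and $\dot g_n\to0$ in $H^{-1}_{loc}$. Pairing the first residual with $Z$ gives $m=0$.

Otherwise we may assume $k_n\to k$, so that $ikg=\dot g+m\Lambda W$ and $ik\dot g=-Lg$. If $k=0$, then $Lg=0$ and $\dot g=-m\Lambda W$, and the orthogonality conditions give the claim. If $k\ne0$, then $L\dot g=k^2\dot g$, so $\dot g=0$. Thus $ikg=m\Lambda W$, and $g\perp Z$ gives the claim. ∎

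**Proposition 3.2 (Local energy estimate).** *Suppose that on an interval $I$ one has $\sup\lambda\le C_0\inf\lambda$ and $\|(g,v)\|_{\mathcal H}\le\varepsilon$, with $\varepsilon$ small in terms of $C_0$. Then*
$$\int_I\Big(\|\vec g\|_1^2+\int\frac{g^2}{\langle y\rangle^3}\Big)ds\lesssim_{C_0}\varepsilon^2+\int_I\Big(\beta^4+\int\frac{G^2}\rho+\int\frac{|g|^{p+1}}{\langle y\rangle}\Big)ds.$$

*Proof.* The Hessian of $\langle x\rangle$ has radial eigenvalue $\langle x\rangle^{-3}$ and tangential eigenvalue $\langle x\rangle^{-1}$. Also $-\Delta^2\langle x\rangle\ge(d-1)(d-3)\langle x\rangle^{-3}$. So, for small $c_1>0$, the function $\Xi_1=\langle x\rangle-c_1\langle x\rangle^{1-1/d}$ satisfies $\nabla^2\Xi_1\gtrsim\rho$ and $-\Delta^2\Xi_1\gtrsim\langle x\rangle^{-3}$. Put
$$\Xi=A^2\Xi_1(\cdot/A),\qquad\mathcal A=\nabla\Xi\cdot\nabla+\tfrac12\Delta\Xi-c_2\rho_A,$$
with $c_2>0$ small. Then $|\nabla\Xi|\lesssim\min(|x|,A)$ and $|\Delta\Xi|\lesssim\langle x/A\rangle^{-1}$.

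Normalize $\inf\lambda=1$. We differentiate $-\langle\dot g,\mathcal Ag\rangle=O_A(\varepsilon^2)$ with $g,\dot g$ expressed in the original variables $(t,x)$. There, the last terms of both equations (3.2) are absent, and all weights are comparable to their rescaled versions. The free part of the equation contributes
$$\int\nabla^2\Xi(\nabla g,\nabla g)+c_2\rho_A(\dot g^2-|\nabla g|^2)+\big(\tfrac{c_2}2\Delta\rho_A-\tfrac14\Delta^2\Xi\big)g^2\ \ge\ c\|\vec g\|_A^2+c_A\int\frac{g^2}{\langle x\rangle^3}.$$
The other terms are bounded as follows, with $c,C$ independent of $A$.

- The potential contributes at most $C\|\langle x\rangle^{-2}g\|^2$, after an integration by parts.
- The term with $m$ is at most $C|m|\|\vec g\|_A$.
- The term with $G_1$ is at most $C_A\|G_1/\sqrt\rho\|\|\vec g\|_1$.
- For the nonlinear term, let $\mathcal N=\int_0^gN$, so that $N(g)\nabla g=\nabla\mathcal N-\partial_W\mathcal N\,\nabla W$. By (3.1), $|\mathcal N|+|gN(g)|\lesssim|g|^{p+1}$ and $|\partial_W\mathcal N|\lesssim W^{p-2}g^2$. This term is therefore at most $C\|\langle x\rangle^{-2}g\|^2+C_A\int|g|^{p+1}/\langle x\rangle$.

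By (3.3), $\|G_1/\sqrt\rho\|\lesssim\|G/\sqrt\rho\|+\beta^2+\varepsilon\|\vec g\|_1$. Denote the right side of the proposition by $\mathcal S$. For $\varepsilon$ small in terms of $A$, we obtain
$$c\int_I\|\vec g\|_A^2+c_A\int_I\int\frac{g^2}{\langle y\rangle^3}\le C\int_I\big(\|\langle y\rangle^{-2}g\|^2+m^2\big)+C_A\mathcal S.$$

Now multiply (3.2) by $\min(1,\operatorname{dist}(s,I^c))$, take the Fourier transform in $s$, and apply Lemma 3.1. The cutoff costs $C_A\varepsilon^2$. The residuals $\ell\Lambda g$, $\ell\Lambda_0\dot g$ and $N(g)$ have size $C_A\varepsilon^{p-1}\|\vec g\|_1$ in the norms of that lemma. Hence
$$\int_I\big(\|\langle y\rangle^{-2}g\|^2+m^2\big)\le(\gamma+C_A\varepsilon^{2(p-1)})\int_I\|\vec g\|_A^2+C_A\mathcal S.$$
Choose $\gamma$ small, which fixes $A$, and then $\varepsilon$ small. ∎

## 4. Construction: Basic idea

We now set up a bootstrap argument on $[T,t_0]$ which is uniform as $T\to0$. Put
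$$\lambda_*(t)=t^{1+\nu},\qquad b(t)=t^\nu,\qquad M=\begin{cases}128\pi^2\nu|\log t|,&d=4,\\ \|\Lambda W\|^2,&d\ge5.\end{cases}$$
Let $\varepsilon(t)=K\sqrt M\,b$ if $d\le5$, with $K$ a large constant. Let $\varepsilon(t)=b^{1/2+\sigma}$ with $\sigma=1/(4d)$ if $d\ge6$.

We will choose a *driving wave* $h$. The pair $\vec h$ is continuous in $\mathcal H$ except for finitely many jumps, which vanish in $|x|<t$. We define $w$ by requiring that $\vec w$ be continuous and that $u=w+h$ solve (NLW) between the jumps. Section 2 applies to $w$, with
$$\mathcal F=f(w+h)-f(w)-(\partial_{tt}-\Delta)h.$$
We write $\tilde h(y)=\lambda^{(d-2)/2}h(\lambda y)$ and $a_\pm=\langle v\pm\kappa g,Y\rangle$.

Let $\Psi_T$ be the projection of $\chi(b(T)y)\Lambda W$ on $Y^\perp$. For $|\alpha|\le\varepsilon(T)^{3/2}$, the data at $T$ are
$$\lambda=\lambda_*(T),\qquad g=\frac\alpha{2\kappa}Y,\qquad v=\frac\alpha2Y-\lambda_*'(T)\Psi_T.$$
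Thus $a_+(T)=\alpha$ and $a_-(T)=0$. The bootstrap assumptions are
$$|\lambda/\lambda_*-1|\le\eta_1,\quad\|(g,v)\|_{\mathcal H}\le\varepsilon,\quad|a_\pm|\le\varepsilon^{3/2},\quad\text{and, if }d\ge6,\quad|\beta|\le3\lambda_*'. \tag{4.1}$$
Under (4.1), the interval $[t/2,t]$ has length $O(1/b)$ in the variable $s$. In Sections 4–8, $o(\cdot)$ refers to $t\to0$, uniformly in $T\le t$ and in $\alpha$.

**Proposition 4.1 (Main estimates).** *One can choose $h$, $K$, $\eta_1\in(0,\frac14]$ and a function $\mathcal D$ with*
$$|\mathcal D(z)-1|\le\tfrac23|z-1|\qquad(|z-1|\le\eta_1),$$
*such that $h$ is radial if $d\neq6$ and, for small $t_0$, the following hold as long as (4.1) does.*

1. *$\|\vec h\|_{\mathcal H}=o(1)$ and $\langle G,Y\rangle=o(\varepsilon^{3/2})$.*
2. *$\|(g,v)\|_{\mathcal H}\le\varepsilon/2$ and, if $d\ge6$, $|\beta|\le2\lambda_*'$.*
3. *With $P=\lambda_*''\,\mathcal D(\lambda/\lambda_*)$ and $\bar\beta(t)=\lambda_*'(T)+\int_T^tP$,*
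$$\lambda(t)=\lambda_*(T)+\int_T^t\bar\beta+o(\lambda_*(t)).$$

## 5. Construction: Dimensions 4 and 5

We prove Proposition 4.1 with $\mathcal D(z)=z^{(d-4)/2}$ and $\eta_1=\frac14$. The virial identity bounds the speed of the bubble from below, and the energy bounds it from above.

**The driving wave.** Let $c_d=-\langle V,\Lambda W\rangle=\frac{d-2}2\int f(W)>0$, and set
$$H=c_d^{-1}M\lambda_*''\lambda_*^{(4-d)/2}.$$
Then $H$ is a constant times $Mt^\gamma$, where $\gamma=\nu-1$ for $d=4$ and $\gamma=(\nu-3)/2$ for $d=5$. In both cases $\gamma>-(d-2)/2$.

Let $\varphi$ be the radial free wave with data $(0,\varphi_1)$, where $0\le\varphi_1\in C_c^\infty(4<|x|<5)$ is nonzero. The Kirchhoff–Poisson formula gives $|\varphi|\lesssim\langle t\rangle^{-(d-1)/2}$, and $|\nabla\varphi|\lesssim\langle t\rangle^{-d}$ for $|x|\le t/2$. The integral $\int_0^\infty\mu^{\gamma-1}\varphi(1/\mu,0)\,d\mu$ is the value at $(1,0)$ of the free wave with data $(0,c|x|^{\gamma-1})$, $c>0$. By the same formula, it is a positive multiple of $\gamma+2$. We normalize it to be $1$. Define
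$$h(t,x)=\int_0^{2^{j+1}}H(\mu)\,\varphi\Big(\frac t\mu,\frac x\mu\Big)\frac{d\mu}\mu,\qquad2^j\le t<2^{j+1}.$$
The jumps are supported in $|x|\ge3t$, and $h$ is supported in $|x|\le11t$. Moreover $\|\vec h\|_{\mathcal H}\lesssim Ht^{(d-2)/2}=o(1)$, and
$$|h|\lesssim H,\qquad|\nabla h|\lesssim H/t\ \ (|x|\le t/2),\qquad h(t,0)=H(t)\big(1+o(M^{-1/2})\big).$$
For $d=4$, the relative error in the last formula is $O(1/|\log t|)$.

It follows that $|\tilde h|\lesssim Mb^2$. Since $h$ is a free wave,
$$|G-V\tilde h|\lesssim|\tilde h|\big(W^{p-2}(|g|+|\tilde h|)+|g|^{p-1}+|\tilde h|^{p-1}\big).$$
By the Hardy, Sobolev and Hölder inequalities, the bracket is $O(b^{1/6})$ in $L^2(|y|\lesssim1/b)$. The largest term is $|\tilde h|^{4/3}$ for $d=5$. Also $\|V(\tilde h-\tilde h(0))\|\lesssim Mb^3$. Therefore
$$\|G-c_d^{-1}M\lambda P\,V\|=o(\sqrt M\,b^2). \tag{5.1}$$
This proves (1).

**A corrected scale.** Fix a small $\delta>0$. Choose a smooth nonincreasing $\chi_\delta$, equal to $1$ near $0$ and supported in $[0,\delta]$, with $|r\chi_\delta'|\le\delta$. It is always evaluated at $|x|/t$. Below, $o(\cdot)$ may depend on $K$ and $\delta$, while $C$ and $O(\cdot)$ do not depend on $\delta$. We have $\int\chi_\delta(\Lambda W)^2dy=M+o(\sqrt M)$. Set
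$$\beta=-M^{-1}\langle v,\chi_\delta\Lambda W\rangle=O(b),\qquad\zeta=\lambda-M^{-1}\lambda\langle g,\chi_\delta\Lambda W\rangle.$$
A direct computation gives
$$\frac d{dt}\big(\lambda\langle g,\chi_\delta\Lambda W\rangle\big)=-M\beta+\ell\int\chi_\delta(\Lambda W)^2-\ell\langle g,\chi_\delta\Lambda_0\Lambda W\rangle+\lambda\langle g,(\partial_t\chi_\delta)\Lambda W\rangle.$$
On $|y|\lesssim1/b$, Hardy's inequality gives $\int|g\Lambda W|\lesssim\varepsilon b^{(d-6)/2}=o(M)$ and $\int|g\Lambda_0\Lambda W|\lesssim\varepsilon b^{-1/2}$. For $d=4$, the second bound uses $\Lambda_0\Lambda W=O(\langle y\rangle^{-4})$. Since $|\ell|\lesssim\varepsilon$, we get
$$\zeta=(1+o(1))\lambda,\qquad\zeta'=\beta+o(b). \tag{5.2}$$

**Lower bound.** Let $\mathcal V=-\int\chi_\delta\,\partial_tw\,\Lambda w\,dx$. The localized virial identity reads
$$\mathcal V'=\int\chi_\delta v^2-\langle G,\chi_\delta\Lambda(W+g)\rangle+O\Big(\int|r\partial_r\chi_\delta|\Big(|\nabla_{t,x}w|^2+\frac{w^2}{r^2}+|w|^{p+1}\Big)dx\Big).$$
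The last term is $O(\delta\varepsilon^2)+o(Mb^2)$, because the tail of $W$ contributes at most $C_\delta b^{d-2}$. Also $\|\chi_\delta\Lambda g\|\lesssim\delta\varepsilon/b$. By Cauchy–Schwarz and (5.1),
$$\mathcal V'\ge M\beta^2+M\lambda P-(C\delta+o(1))Mb^2,\qquad\frac{\mathcal V}{M\zeta}=\beta+(O(\delta)+o(1))b.$$
Together with (5.2), this gives $(\mathcal V/(M\zeta))'\ge P-(C\delta+o(1))b/t$. As $\beta(T)=(1+o(1))\lambda_*'(T)$, integration yields
$$\beta\ge\bar\beta-(C\delta+o(1))b. \tag{5.3}$$

**Upper bound.** By (2.2) and (5.1),
$$\frac{d\mathcal K}{dt}=\frac{MP}{c_d}\langle V,v\rangle+o\Big(\frac{Mb^2}t\Big),\qquad\langle V,v\rangle=c_d\lambda'+\lambda\frac d{dt}\langle V,g\rangle+O(\varepsilon^2).$$
We have $|\langle V,g\rangle|\lesssim\varepsilon$ and $|P'|\lesssim P/t$. So integration by parts removes the term with $\langle V,g\rangle$ and replaces $\lambda'$ by $\zeta'$, at a cost $o(Mb^2)$. Since $M$ is slowly varying,
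$$\frac{\mathcal K}M=\tfrac12\lambda_*'(T)^2+\int_T^tP\beta+o(b^2). \tag{5.4}$$
By (2.1) and Cauchy–Schwarz, $\frac12\beta^2\le\mathcal K/M+o(b^2)$. Since $\bar\beta'=P>0$ and $\bar\beta\asymp b$,
$$\bar\beta(\beta-\bar\beta)\le\tfrac12(\beta^2-\bar\beta^2)\le\int_T^t\bar\beta'(\beta-\bar\beta)+o(\bar\beta^2).$$
Thus $S=\sup_{[T,t]}(\beta/\bar\beta-1)_+$ satisfies $S\le S/2+o(1)$. With (5.3), we obtain $|\beta-\bar\beta|\le(C\delta+o(1))b$.

As $\delta$ is arbitrary, (5.2) proves (3). Finally, (5.4) and (2.1) give $\|(g,v)\|_{\mathcal H}^2\le C'Mb^2$ for small $t_0$, with $C'$ independent of $K$. This proves (2) when $K$ is large. ∎

## 6. The spectral theory of the linearized operator

Let $d\ge6$. We look for a frequency at which radiation pushes the scale in the right direction. We repeatedly use the following consequence of Gronwall's lemma. If $-\psi''+q\psi-k^2\psi=\Sigma$ with $|q|\lesssim r^{-2}$, then $|\psi|_k:=|\psi|+|\psi'|/k$ satisfies
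$$|\psi|_k(r)\lesssim_c|\psi|_k(r')+\frac1k\Big|\int_{r'}^r|\Sigma|\Big|,\qquad r,r'\ge c/k. \tag{6.1}$$
Let $e_k$ be the smooth radial solution of $Le_k=k^2e_k$ with $e_k(0)=\Lambda W(0)$.

**Lemma 6.1 (Small frequencies).** *For bounded $k>0$, one has $|e_k-\Lambda W|\lesssim k^2\langle kr\rangle^{-(d-1)/2}$. There are $c_0,r_2>0$ such that $|e_k-\Lambda W|\gtrsim k^2$ on $[r_2,c_0/k]$ for small $k$.*

*Proof.* It suffices to treat small $k$. Fix $r_1$ beyond the unique zero of $\Lambda W$. On $[0,r_1]$ we have $e_k=\Lambda W+O(k^2)$. For $r\ge r_1$,
$$\Big(\frac{e_k}{\Lambda W}\Big)'=-\frac{k^2}{r^{d-1}(\Lambda W)^2}\int_0^re_k\,\Lambda W\,\varrho^{d-1}d\varrho.$$
As long as $|e_k-\Lambda W|\le C_1k^2$, the integral is $\int_0^r(\Lambda W)^2\varrho^{d-1}d\varrho+O(C_1k^2r^2)$. This is comparable to $1$ for $kr\le c_0$, and then $-(e_k/\Lambda W)'\asymp k^2r^{d-3}$. For $C_1$ large and $c_0$ small, integration improves the assumed bound and gives both estimates up to $c_0/k$. Beyond that point, apply (6.1) to $r^{(d-1)/2}e_k$. ∎

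Let $\Theta$ be a real, $L^2$-normalized spherical harmonic, of degree $0$ if $d\ge7$ and of degree $2$ if $d=6$. On functions $r^{-(d-1)/2}\psi(r)\Theta$, the operator $L$ acts as $-\partial_{rr}+q$, where
$$q=\frac{(d-1)(d-3)}{4r^2}-V\quad(d\ge7),\qquad q=\frac{63}{4r^2}-V\quad(d=6).$$
Normalize the regular solution of $-\psi''+q\psi=k^2\psi$ by
$$\psi_k=(1-\chi(r))\big(e^{ikr}+S(k)e^{-ikr}\big)+\tilde\psi_k,\qquad|S(k)|=1,\quad|\tilde\psi_k|+|\tilde\psi_k'|\lesssim\langle r\rangle^{-1}.$$
By the Volterra equation for the Jost solutions, these bounds and $|\partial_k\psi_k|\lesssim\langle r\rangle$ hold locally uniformly in $k>0$. Hence
$$D(k)=-\frac1{4Mk^2}\int_0^\infty U|\psi_k|^2\,dr$$
is $C^1$. Note that $U>0$ for $r<r_0=\sqrt{d(d-2)}$, that $U<0$ for $r>r_0$, and that $-U\asymp r^{-4}$ at infinity.

**Lemma 6.2 (A good frequency).** *There is $k_0>0$ with $D(k_0)>0$ and $|k_0D'(k_0)|<\frac12D(k_0)$.*

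*Proof.* We first show that $D$ is positive for small $k$ and bounded above. For $k$ bounded away from zero, the upper bound follows from (6.1), which gives $|\psi_k|\lesssim1$ on $r\ge r_0$.

Let $d\ge7$. Differentiate $(-\Delta-V_\lambda)\partial_\lambda W_\lambda=0$ in $\lambda$ and pair with $\Lambda W$, to get $\int U(\Lambda W)^2=0$. Expanding $e_k$ around $\Lambda W$, Lemma 6.1 gives, for small $k$,
$$\int_{\mathbb R^d}Ue_k^2\le Ck^2-ck^4\int_{r_2}^{c_0/k}r^{d-5}dr\le Ck^2-c'k^{8-d}<0.$$
By Lemma 6.1 and (6.1), $|\psi_k|\asymp k^{(d-5)/2}r^{(d-1)/2}|e_k|$. Thus $0<D(k)\lesssim k^{d-7}(1+k^{8-d})\lesssim1$.

Let $d=6$. Since $r^2V\le12$, we have $q\ge15/(4r^2)$. By comparison, the regular solution at $k=0$ grows at least like $r^{5/2}$. Normalize the regular solutions at the origin. Fatou's lemma on $r>r_0$ then shows that $\int U\psi^2\to-\infty$ as $k\to0$, so $D>0$ for small $k$. Also $|\psi_k|$ is convex on $[0,1/k]$. With (6.1), this gives $|\psi_k|\lesssim\min(kr,1)$, and so $D\lesssim1$.

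Let $(0,\bar k)$ be the maximal interval on which $D>0$. Suppose that $|kD'/D|\ge\frac12$ on all of it, so that $kD'/D$ has constant sign. If it is negative, $D\to\infty$ as $k\to0$. If it is positive, then $\bar k=\infty$ and $D\to\infty$ as $k\to\infty$. Both are impossible. ∎

## 7. Construction: Dimensions $d\ge6$

We prove Proposition 4.1 with $\mathcal D(z)=D(k_0z)/D(k_0)$. Lemma 6.2 provides $\eta_1$.

**One pulse.** Fix a real $a\in C_c^\infty(\frac14,\frac34)$ with $\int a^2=1$. For $k$ near $k_0$ and $B\ge16$, set
$$\Psi_{k,B}(\tau,r)=e^{ik\tau}\Big[(1-\chi(r))\Big(a\big(\tfrac{\tau+r}B\big)e^{ikr}+S(k)\,a\big(\tfrac{\tau-r}B\big)e^{-ikr}\Big)+a\big(\tfrac\tau B\big)\chi\big(\tfrac rB\big)\tilde\psi_k(r)\Big].$$
For $\tau\le0$, this is the incoming wave $a(\frac{\tau+r}B)e^{ik(\tau+r)}$. For $\tau\ge B$, it is purely outgoing. In both cases it is supported in $r\ge B/4$. We claim that
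$$r^{-\frac{d-1}2}|(\partial_{\tau\tau}-\partial_{rr}+q)\Psi_{k,B}|\lesssim\langle r\rangle^{-\frac{d+3}2}\min(1,\langle r\rangle/B). \tag{7.1}$$
For $r\le2$, compare with $a(\tau/B)e^{ik\tau}\psi_k$. For $r\ge2$, the travelling waves are annihilated by $\partial_{\tau\tau}-\partial_{rr}$, and
$$(-\partial_{rr}+q-k^2)\tilde\psi_k=-q(e^{ikr}+Se^{-ikr}).$$
On $2\le r\le B$, what remains are the terms $q\,(a(\frac{\tau\pm r}B)-a(\frac\tau B))$ and $O(\tilde\psi_k/B)$, which are $O(1/(Br))$. On $r\ge B$, every term is $O(r^{-2})$.

**The driving wave.** Let $T_0=T$ and $T_{j+1}=T_j+\Delta_j$, where
$$\Delta_j=T_j\,b(T_j)^{3/4},\qquad\omega_j=k_0/\lambda_*(T_j),\qquad A_j^2\omega_j^2D(k_0)=\lambda_*''(T_j).$$
Put $\lambda_j=\lambda(T_j)$, $k_j=\omega_j\lambda_j$ and $B_j=\Delta_j/\lambda_j\asymp b^{-1/4}$. Define
$$h_j=A_jr^{-\frac{d-1}2}\,\Theta\operatorname{Re}\Psi_{k_j,B_j}\Big(\frac{t-T_j}{\lambda_j},\frac r{\lambda_j}\Big),\qquad h=\sum_{T_i\le4T_j}h_i\quad\text{on }[T_j,T_{j+1}).$$
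For $t\le T_i$, the pulse $h_i$ does not depend on $\lambda_i$. So $h$ and $w$ are defined successively on the windows $[T_j,T_{j+1})$, and they depend continuously on $\alpha$. The jump at $T_j$ consists of $O(1)$ pulses, supported in $r\ge2T_j$.

At most three pulses meet at any point, and $\|\vec h_i\|_{\mathcal H}^2\lesssim\lambda_*''(T_i)\Delta_i$. Hence $\|\vec h\|_{\mathcal H}^2\lesssim b$. The $A_i$ increase with $i$, and $A_j\lambda_j^{-1/2}\asymp b$. On the $j$-th window, $|\lambda/\lambda_j-1|\lesssim B_j\varepsilon\lesssim b^{1/4}$, and the other pulses lie in $|y|\gtrsim B_j$. Let $\mathcal R$ be $(\partial_{tt}-\Delta-V_\lambda)h$, rescaled like $G$. By (7.1),
$$|\tilde h|\lesssim b\langle y\rangle^{-\frac{d-1}2},\qquad|\mathcal R|\lesssim b^{9/8}\langle y\rangle^{-\frac{d+2}2},\qquad G=N(g+\tilde h)-N(g)-\mathcal R. \tag{7.2}$$
In particular $|\langle G,Y\rangle|\lesssim b$, which proves (1).

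**The remainder.** By (3.1), $|G|\lesssim|\tilde h|^p+|\tilde h|^{p-1}|g|+|\mathcal R|$. Hence
$$\|G/\sqrt\rho\|\lesssim b^{1+3\sigma}+b^{3\sigma}\|\vec g\|_1.$$
The Sobolev and Hardy inequalities, together with $\langle y\rangle^{-1}\le b^{-1/d}\rho+b$, give
$$\int\frac{|g|^{p+1}}{\langle y\rangle}\lesssim\varepsilon^{p-1}\int\frac{|\nabla g|^2}{\langle y\rangle}\lesssim o(1)\|\vec g\|_1^2+b\varepsilon^2.$$
Proposition 3.2 on $I=[\max(T,t/2),t]$ therefore yields
$$\int_I\|\vec g\|_1^2\,ds\lesssim\varepsilon^2. \tag{7.3}$$
Consequently
$$\int_I|\mathcal K_s|\,ds\lesssim\int_I\|G/\sqrt\rho\|(\|\vec g\|_1+b)\,ds\lesssim b^{1+3\sigma}.$$
Summing over dyadic intervals gives $\mathcal K=o(\varepsilon^2)$. By (2.1), $\|(g,v)\|_{\mathcal H}=o(\varepsilon)$.

**The pressure.** Let $\tilde h_1(y)=\lambda^{d/2}\partial_th(\lambda y)$. On the $j$-th window, put $\tau=(t-T_j)/\lambda_j$ and
$$\Phi=A_j\lambda_j^{-1/2}a(\tau/B_j)e^{ik_j\tau}|y|^{-\frac{d-1}2}\psi_{k_j}\Theta.$$
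On bounded sets, $\tilde h=\operatorname{Re}\Phi+o(b)$ and $\tilde h_1=\operatorname{Re}(ik_j\Phi)+o(b)$. The second relation also holds in $L^1(W\,dy)$. Indeed, $|\tilde h_1|\lesssim b\langle y\rangle^{-(d-1)/2}$ for $|x|\le t/2$, which is integrable against $W$ as $d\ge6$. The region $|x|\ge t/2$ contributes $O(b^{3/2})$ by Cauchy–Schwarz.

Since $L\Phi=k_j^2\Phi$, we have $\langle\Phi,\Lambda W\rangle=0$. Thus
$$\hat\beta:=-M^{-1}\langle v+\tilde h_1,\Lambda W\rangle=\beta+o(b).$$
The computation (3.3), applied to the unforced solution $u$, gives
$$M\hat\beta_s=-\langle N(g+\tilde h),\Lambda W\rangle+\ell\langle\dot g+\tilde h_1,\Lambda_0\Lambda W\rangle.$$
Use Taylor's formula for $N(\tilde h)$ on bounded sets, and (3.1) and (7.2) elsewhere. As $\ell=\hat\beta+m+o(b)$, we get
$$M\hat\beta_s=-\tfrac14\int U|\Phi|^2+\operatorname{Re}\Big(ik_j\hat\beta\langle\Phi,\Lambda_0\Lambda W\rangle-\tfrac14\int U\Phi^2\Big)+o(b^2)+O\big(\|\vec g\|_1^2+b\|\vec g\|_1\big).$$
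We integrate this, using $ds=(1+o(1))d\tau$.

- Over a full window, the first term gives $MA_j^2\omega_j^2D(k_j)\Delta_j=MP(T_j)\Delta_j$, up to $o(b^2B_j)$. An incomplete window gives $O(b^2B_j)=o(b)$.
- The second term oscillates like $e^{ik_j\tau}$ and $e^{2ik_j\tau}$. Since $|\hat\beta|\lesssim b$ and $|\hat\beta_s|\lesssim\varepsilon^2$, one integration by parts bounds it by $C(b^2+B_jb\varepsilon^2)=o(b^2B_j)$ per window.
- The jump of $\hat\beta$ at $T_j$ is $O(b^{(d-1)/2}B_j)=o(b^2B_j)$.
- By (7.3), the last term has total integral $o(b)$.

Since $b^2B_j\asymp\lambda_*''(T_j)\Delta_j$, summation gives $\beta=\bar\beta+o(b)$. This completes (2). Finally $\lambda'=\beta+m$, and (7.3) gives $\int_T^t|m|\,dt\lesssim\lambda_*b^{-1/2}\varepsilon=o(\lambda_*)$. This proves (3). ∎

## 8. End of the proof of Theorem 1.1

It remains to close the bootstrap, to remove the jumps, and to let $T\to0$. By Proposition 4.1(3),
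$$\lambda(t)-\lambda_*(t)=\int_T^t(t-t')\lambda_*''(t')\big[\mathcal D(\lambda/\lambda_*)-1\big]dt'+o(\lambda_*).$$
Hence $\theta=\sup_{[T,t]}|\lambda/\lambda_*-1|$ satisfies $\theta\le\frac23\theta+o(1)$, so $\theta=o(1)$.

By (2.2), $(a_\pm)_s=\pm\kappa a_\pm+o(\varepsilon^{3/2})$, while $\varepsilon_s=O(b\varepsilon)$. So $|a_-|$ never reaches $\varepsilon^{3/2}$. The only possible exit from (4.1) is through $|a_+|=\varepsilon^{3/2}$, and it is transversal. Suppose that every $\alpha$ led to an exit before $t_0$. The sign of $a_+$ at the exit time would then be continuous in $\alpha$, with opposite values at the two endpoints. This is impossible, so (4.1) holds on $[T,t_0]$ for some $\alpha$.

For this $\alpha$, we have $\|\vec w+\vec h-\vec W_{\lambda_*}\|_{\mathcal H}=o(1)$. For small $t_0$, Lemma 2.1 gives an exact solution on $[T,t_0]$ which equals $w+h$ in the cone and stays within $\eta$ of $\vec W_{\lambda_*}$. A weak limit as $T\to0$ is a solution $u$ on $(0,t_0]$ with the same bound, and
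$$\|\vec u(t)-\vec W_{\lambda_*(t)}\|_{\mathcal H(|x|<t)}\to0.$$

We may assume that $\eta$ is small. The data $\vec u(t')-\chi(2x/t')\vec W_{\lambda_*(t')}$ then generate a small global solution, which equals $u$ for $|x|>t\ge t'$. A weak limit as $t'\to0$ is a global solution $u^*$, equal to $u$ for $|x|>t$. Both $\|\vec u^{\,*}(t)\|_{\mathcal H(|x|<t)}$ and $\|\vec W_{\lambda_*}\|_{\mathcal H(|x|>t)}$ tend to zero. So (1.1) holds with $\vec u^{\,*}(0)$. ∎

## 9. Rigidity in dimension 6: The sign of the pressure

From now on, $d=6$ and all functions are radial. We prove that the pressure has a fixed sign, and then that this property survives a forcing term.

**Lemma 9.1 (Sign at every frequency).** *For each $k_*$ there is $c>0$ such that $\int e_k^2\,\Lambda W\ge ck^2$ for $0<k\le k_*$.*

*Proof.* Let $\psi=r^{5/2}e_k(\sqrt{24}\,r)$, $z=(1+r^2)^{-1}$ and $\xi=12k^2$. Then $\psi''=(q-2\xi)\psi$, with $q=\frac{15}{4r^2}-48z^2$. Put $I_n=\int_0^\infty z^n\psi^2dr$. The integral in the statement is a positive constant times $J=2I_3-I_2$.

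We have $(\psi^2)'''=4(q-2\xi)(\psi^2)'+2q'\psi^2$. Multiplying by $rz^n$ and integrating by parts gives, for $n\ge2$,
$$\xi\big[(1-2n)I_n+2nI_{n+1}\big]+n(4-n^2)I_{n+1}+(2n+1)(n^2+n-24)I_{n+2}+(n+1)(48-2n-n^2)I_{n+3}=0. \tag{9.1}$$

We use two positive quantities. The solution at $\xi=0$ is proportional to $\psi_0=r^{5/2}(1-r^2)z^3$, and $\psi_0^2=r(z^2-6z^3+13z^4-12z^5+4z^6)$. The Wronskian $\mathcal W=\psi_0\psi'-\psi_0'\psi$ satisfies
$$(\mathcal W^2)'=-2\xi\big(\psi_0^2(\psi^2)'-(\psi_0^2)'\psi^2\big).$$
Therefore
$$0<-\int z'\mathcal W^2=2\xi\int\psi^2\big(z'\psi_0^2+2z(\psi_0^2)'\big)=4\xi P_1,$$
where
$$P_1=-4I_3+41I_4-146I_5+237I_6-180I_7+52I_8.$$
The second quantity is $P_2=I_5-2I_6+I_7=\int z^5(1-z)^2\psi^2$. It is bounded below for $0\le k\le k_*$.

The relations (9.1) with $n=6,5,4,3,2$ express $I_8,I_5,I_4,I_3,I_2$, in this order, through $I_6$ and $I_7$. The result is
$$\begin{aligned}
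27\xi P_2&=-(13\xi+315)I_6+(15\xi+390)I_7,\\
945\xi^3P_1&=(2310\xi^4+73823\xi^3+637710\xi^2+1668240\xi+907200)I_6\\
&\quad-(2520\xi^4+85836\xi^3+771468\xi^2+2054880\xi+1123200)I_7,\\
945\xi^3J&=(1312\xi^3-32760\xi^2-139440\xi+2116800)I_6\\
&\quad-(384\xi^3-35808\xi^2-197280\xi+2620800)I_7.
\end{aligned}$$
Eliminating $I_6$ and $I_7$ gives
$$\begin{aligned}(70\xi^4+3651\xi^3+47748\xi^2+148320\xi+86400)\,J&=8(68\xi^3+1689\xi^2-4740\xi+25200)P_1\\&\quad+64\xi(40\xi^3+1396\xi^2+11625\xi+24675)P_2.\end{aligned}$$
The coefficient of $P_1$ is positive, because $4740^2<4\cdot1689\cdot25200$. Hence $J\gtrsim\xi$. ∎

Let $\phi_\lambda=\lambda^{-1}\partial_\lambda W_\lambda$ and $\Gamma_\lambda=\partial_\lambda\phi_\lambda$, omitting the index when $\lambda=1$. Explicitly,
$$\phi_\lambda=\frac{1152(r^2-24\lambda^2)}{(r^2+24\lambda^2)^3}.$$
Thus $\Gamma_\lambda$ and $\partial_\lambda\Gamma_\lambda$ are $O(\langle r\rangle^{-6})$ for $\lambda$ near $1$, and
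$$\phi=-\Lambda W,\qquad L\Gamma=2\phi^2,\qquad\int\phi^3=0,\qquad\langle\phi_\lambda,\Gamma_\lambda\rangle=-M\lambda^{-3}. \tag{9.2}$$
With $\omega=r^{-1/4}\langle r\rangle^{-7/4}$, define $\|g\|_*=\|\omega g\|$ and $\|F\|_{**}=\|r^2\omega F\|$.

**Lemma 9.2 (Forced version).** *Let $k\ne0$, $m\in\mathbb C$, and let $g\in H^1$ be complex with $g\perp Z$. Set*
$$F=(L-k^2)g+ikm\phi,\qquad Q=\langle|g|^2,\phi\rangle+\operatorname{Re}\big(ik\bar m\langle g,\Gamma\rangle\big)-M|m|^2.$$
*Then, with constants independent of $k$,*
$$Q\le-c(\|g\|_*^2+|m|^2)+C\big(\|F\|_{**}^2+|\langle F,\phi\rangle/k|^2\big). \tag{9.3}$$
*If $|k|$ is small, one also has*
$$\|g\|_*^2\lesssim\|F\|_{**}^2+|k|\,\|\langle r\rangle^{-3/2}g\|^2. \tag{9.4}$$

*Proof.* We may assume $k>0$. The formula $(-\Delta)^{-1}F=\frac14\int\max(r,\varrho)^{-4}F(\varrho)\varrho^5d\varrho$ and Schur's test give
$$\|(-\Delta)^{-1}F\|_*\lesssim\|F\|_{**}. \tag{9.5}$$

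*Large $k$.* Let $\theta=m/(ik)$ and $\varphi=g+\theta\phi$, so that $(L-k^2)\varphi=F$. Put $n=\|\varphi\|_*+\|F\|_{**}$. Pairing the equation with $Z$ and with $\Gamma$ gives $|\theta|+|\langle\varphi,\Gamma\rangle|\lesssim n/k^2$. Hence $|m|\lesssim n/k$ and $Q=\langle|\varphi|^2,\phi\rangle+O(n^2/k^2)$.

Since $\int_0^\infty(1-r^2)(1+r^2)^{-3}dr=\pi/8$, we can fix $r_1\in(0,1)$ with $\int_{r_1}^\infty\phi\,dr<0$. Let $\psi=r^{5/2}\varphi$. On $r\ge r_1$, variation of constants gives
$$\psi=\alpha_+e^{ikr}+\alpha_-e^{-ikr}+k^{-1}O\big(|\psi|_k(r_1)+r^{1/2}\|F\|_{**}\big),$$
with $|\alpha_+|+|\alpha_-|\asymp|\psi|_k(r_1)$. As $\phi<0$ on $(0,r_1)$, the Riemann–Lebesgue lemma yields, for large $k$,
$$\langle|\varphi|^2,\phi\rangle\le-c|\psi|_k(r_1)^2+C\|F\|_{**}^2.$$

It remains to see that $\|\varphi\|_*\lesssim|\psi|_k(r_1)+\|F\|_{**}$. Fix a small $c_1>0$. On $r\ge c_1/k$, this bound holds for $|\varphi|+|\varphi'|/k$, by (6.1) and Hardy's inequality. For $r\le r_1$ we use here that $k^{-1}\lesssim r$. On $r\le c_1/k$, apply (9.5) to $\chi(kr/c_1)\varphi$. The commutator has just been bounded, and the term with $k^2+V$ is absorbed because $c_1$ is small. This proves (9.3) for $k$ larger than some $k_*$.

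*Bounded $k$.* We first find a particular solution. The operator $(-\Delta)^{-1}V$ is compact for $\|\cdot\|_*$. By (9.5) and the Fredholm alternative, $(g,c)\mapsto Lg+c\phi$ is an isomorphism from $\{g\perp Z,\ \|g\|_*<\infty\}\times\mathbb C$ onto $\{\|F\|_{**}<\infty\}$. By perturbation, for small $c_1$ we can solve
$$(L-k^2\mathbf 1_{r\le c_1/k})g_1+ikm_1\phi=F,\qquad\|g_1\|_*+|km_1|\lesssim\|F\|_{**}.$$
Pairing with $\phi$ gives $|m_1|\lesssim\|F\|_{**}+|\langle F,\phi\rangle|/k$. The equation on $r\asymp1/k$ gives $|g_1|+r|g_1'|\lesssim k\|F\|_{**}$ at $r=c_1/k$.

Redefine $g_1$ for $r\ge c_1/k$ as the solution of $(L-k^2)g_1+ikm_1\phi=F$ with these Cauchy data. By (6.1) and Hardy's inequality, we still have $\|g_1\|_*\lesssim\|F\|_{**}$. Adding a multiple of the trivial solution $(-\phi,ik)$ restores $g_1\perp Z$ and preserves the bounds.

The difference $(g-g_1,m-m_1)$ solves the homogeneous problem and is locally square integrable. It therefore equals $\gamma(g_0,m_0)$ for some $\gamma\in\mathbb C$, where
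$$g_0=e_k-\theta_k\phi,\qquad m_0=ik\theta_k,\qquad\theta_k=-\langle e_k,Z\rangle=-1+O(k^2).$$
Lemma 6.1 gives $\|g_0\|_*+|m_0|\lesssim k$. By (9.2) and Lemma 9.1,
$$Q(g_0,m_0)=\langle g_0^2,\phi\rangle+k^2\theta_k\langle e_k,\Gamma\rangle=\langle g_0^2,\phi\rangle+2\theta_k\langle e_k,\phi^2\rangle=\langle e_k^2,\phi\rangle\le-ck^2.$$
For $k\le k_*$, $Q$ is a uniformly bounded Hermitian form for the norm $\|g\|_*+|m|$. So (9.3) follows.

Finally, let $k$ be small. By Lemma 6.1, the $*$-norm of $g_0$ on $c_0/(2k)\le r\le c_0/k$ is $\gtrsim k$. Thus $|\gamma|k\lesssim\|g_1\|_*+k^{1/2}\|\langle r\rangle^{-3/2}g\|$, which gives (9.4). ∎

## 10. Rigidity in dimension 6: End of the proof

We show that the scale is asymptotically concave, whatever the radiation.

**Proposition 10.1 (Asymptotic concavity).** *There is $\eta_2>0$ with the following property. Let $J$ be a bounded open interval, let $\tau_n\to\infty$, and let $u_n$ be radial solutions on $\tau_nJ$ with*
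$$\|\vec u_n(t)-\vec W_{\lambda_n(t)}\|_{\mathcal H}\le\varepsilon_n\to0,\qquad|\log\lambda_n|\le\eta\le\eta_2.$$
*Then a subsequence of $\lambda_n(\tau_n\cdot)$ converges locally uniformly on $J$ to a concave function.*

*Proof.* We drop the index $n$ and assume, as we may, that $\varepsilon\ge1/\tau$. Here $o(\cdot)$ refers to $n\to\infty$.

*Step 1: a priori bounds.* Modulate as in Section 3, with $G=0$. The radial bound $|g|\lesssim\varepsilon r^{-2}$ lets us absorb the cubic term in Proposition 3.2. By (3.3), $|\beta_s|\lesssim\|\vec g\|_1^2+\beta^2$. Since $\ell=(\log\lambda)_s$, an integration by parts gives
$$\int\beta^2\le2\int\beta\ell+\int m^2\lesssim\varepsilon+\int\|\vec g\|_1^2+\eta\int\beta^2.$$
Hence the left side of Proposition 3.2 is $O(\varepsilon^2)$, and $\int\beta^2\lesssim\varepsilon$.

We now return to the original variables, and redefine $\lambda$ and $g=u-W_\lambda$ by the fixed condition $\langle g,Z\rangle=0$. This changes $\lambda$ by $O(\|\vec g\|_1)$, and makes it a smooth function of $\langle u,Z\rangle$. With $\mathfrak n^2=\|g\|_*^2+\lambda'^2$, we get
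$$\int\mathfrak n^2dt\lesssim\varepsilon,\qquad\int\|\langle r\rangle^{-3/2}g\|^2dt\lesssim\varepsilon^2,\qquad|\lambda''|\lesssim\mathfrak n\lesssim\varepsilon. \tag{10.1}$$

*Step 2: localization.* Fix $\zeta_0\in C_c^\infty(J)$, and let $\zeta=\zeta_0(t/\tau)$. Set
$$\tilde g=\zeta\chi(r/\tau)g,\qquad\tilde m=\zeta\lambda',\qquad X^2=\int\zeta^2\mathfrak n^2,\qquad\bar X^2=\frac1\tau+\int_{\tau J}\mathfrak n^2.$$
The equation for $g$ is
$$g_{tt}+Lg=N_\lambda(g)+(V_\lambda-V)g-\lambda''\partial_\lambda W_\lambda-\lambda'^2\partial_\lambda^2W_\lambda,$$
and $|N_\lambda(g)|\lesssim\varepsilon r^{-2}|g|$. The commutators with the cutoffs are $O(\varepsilon/\tau)$ in $L^2$. Thus $F=\tilde g_{tt}+L\tilde g+\tilde m'\phi$ satisfies
$$\Big(\int\|F\|_{**}^2dt\Big)^{1/2}\le C\eta X+o(\bar X). \tag{10.2}$$

For fixed $\mu$ near $1$, the function $\langle\tilde g,\Gamma_\mu\rangle$ and its second time derivative have $L^2_t$ norm at most $CX+o(\bar X)$. By interpolation, so does its first derivative, and hence so does $\zeta\langle g_t,\Gamma_\mu\rangle$. The same holds for $\partial_\mu\Gamma_\mu$. Integrating in $\mu$, we find
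$$\|\zeta\langle g_t,\Gamma\rangle\|_{L^2_t}\lesssim\bar X,\qquad\|\zeta\langle g_t,\phi_\lambda-\phi\rangle\|_{L^2_t}+\|\zeta\langle g_t,\Gamma_\lambda-\Gamma\rangle\|_{L^2_t}\le C\eta X+o(\bar X). \tag{10.3}$$

*Step 3: the momentum.* Let $\Pi=\langle u_t,\phi_\lambda\rangle=M\lambda'/\lambda+\langle g_t,\phi_\lambda\rangle$. By (9.2),
$$\Pi'=\langle N_\lambda(g),\phi_\lambda\rangle+\lambda'\langle g_t,\Gamma_\lambda\rangle-M(\lambda'/\lambda)^2. \tag{10.4}$$
The region $r\ge\tau$ contributes $O(\varepsilon/\tau)$ to $\langle g_t,\phi_\lambda\rangle$. By (10.1), $\langle g,\chi(r/\tau)\phi_\lambda\rangle$ is $O(\varepsilon\sqrt\tau)$ in $L^2_t$. An integration by parts in time then gives
$$\int\zeta\Pi=-M\int\zeta'\log\lambda+O(\varepsilon). \tag{10.5}$$
So weighted averages of $\Pi$ are $O(1/\tau)$. By (10.4), and (10.3) with a larger cutoff, the variation of $\Pi$ on any fixed compact subinterval of $J$, dilated by $\tau$, is $O(\bar X^2)$. Therefore
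$$\|(\zeta\Pi)'\|_{L^1}\lesssim\bar X^2. \tag{10.6}$$
Moreover, $\tilde\Pi=M\tilde m+\langle\tilde g_t,\phi\rangle$ satisfies
$$\tilde\Pi'=\langle F,\phi\rangle,\qquad\|\tilde\Pi-\zeta\Pi\|_{L^2_t}\le C\eta X+o(\bar X). \tag{10.7}$$

Next, $N_\lambda(g)=g^2-2\min(W_\lambda+g,0)^2$. The last term contributes positively to (10.4) only where $\phi_\lambda<0$ and $|g|\ge W_\lambda$. There $r\lesssim\sqrt\varepsilon$, so this contribution is $O(\varepsilon^{1/4}\|g\|_*^2)$.

Multiply (10.4) by $\zeta^2$ and integrate. Use (10.3), Plancherel's theorem, and (10.5) with the test function $(\zeta_0^2)'$. If $\hat g,\hat m$ are the time Fourier transforms of $\tilde g,\tilde m$, we obtain
$$M\int(\zeta^2)''\log\lambda\le\int Q(\hat g(k),\hat m(k))\,dk+C\eta X^2+o(\bar X^2).$$

*Step 4: splitting the frequencies.* Let $k_1=\bar X^2/\sqrt\varepsilon$. Then $k_1\to0$ by (10.1), and $k_1\tau\to\infty$.

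For $|k|\ge k_1$, apply (9.3). By (10.6) and (10.7),
$$\int_{|k|\ge k_1}|\langle\hat F,\phi\rangle/k|^2dk\le C\eta^2X^2+o(\bar X^2)+O(\bar X^4/k_1),$$
and the last term is $O(\sqrt\varepsilon\bar X^2)$.

For $|k|\le k_1$, use $Q\le-(M-k_1)|\hat m|^2+C\|\hat g\|_*^2$. By (9.4), (10.1) and (10.2), the integral of $\|\hat g\|_*^2$ over these frequencies is at most $C\eta^2X^2+o(\bar X^2)$.

With $X_0^2=\int_{|k|\le k_1}|\hat m|^2\le X^2$, we conclude that
$$M\int(\zeta^2)''\log\lambda+MX_0^2+c(X^2-X_0^2)\le C\eta X^2+o(\bar X^2). \tag{10.8}$$
The constants $c,C$ do not depend on $\zeta_0$.

*Step 5: passing to the limit.* For small $\eta_2$, (10.8) gives $\tau X^2\le C(\zeta_0)+o(\tau\bar X^2)$. We remove the last term by an absorption argument as in [Si]. Let
$$S=\sup\Big\{|I|\int_I\mathfrak n^2:\ 4I\subset\tau J\Big\},$$
where $4I$ is the concentric dilate of $I$. Cutting $2I$ into four equal parts shows that $|I|\int_{2I}\mathfrak n^2\le8S$. Suppose that $S\to\infty$ along a subsequence, and choose $I$ attaining at least $S/2$. Then $|I|\to\infty$ by (10.1). The previous bound, applied on $2I$ with $\zeta=1$ on $I$, gives $S/2\le C+o(S)$. This is absurd, so $S$ is bounded.

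Hence $\lambda(\tau\cdot)$ is bounded in $H^1_{loc}(J)$. A subsequence converges weakly, and locally uniformly, to some $\mu$. Since $k_1\tau\to\infty$, we have $\liminf\tau X_0^2\ge\int\zeta_0^2\mu'^2$. So (10.8) yields
$$(\log\mu)''+(1-C\eta)(\mu'/\mu)^2\le0$$
in the sense of distributions. By restricting to short subintervals and rescaling, we can take $\eta$ arbitrarily small. Thus $\mu''\le0$. ∎

*Proof of Theorem 1.2.* By (1.1), $\|\vec u-\vec W_\lambda\|_{\mathcal H(|x|<2t)}\to0$. The modulation of Section 2 is local, so we may assume that $\lambda\in C^1$ and $\lambda'\to0$. Apply Lemma 2.1 to the data
$$\vec W_{\lambda(t')}+\chi(x/t')\big(\vec u(t')-\vec W_{\lambda(t')}\big).$$
We obtain radial solutions on $(0,t']$ whose distance to $\vec W_{\lambda(t)}$ tends to zero uniformly as $t'\to0$. Proposition 10.1 will be applied to their rescalings.

Let $\varrho(t)$ be the largest $\varrho\le t/2$ such that $\log\lambda$ oscillates by at most $\eta_2$ on $[t-\varrho,t+\varrho]$. This function is Lipschitz, and $\varrho/\lambda\to\infty$ as $t\to0$.

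We claim that $\varrho(t)\gtrsim t$. Suppose that $\varrho(t_n')/t_n'\to0$ along some $t_n'\to0$. Let $t_n$ maximize $(t_n'/2-|t-t_n'|)/\varrho(t)$. The maximum $R_n$ tends to infinity, and $\varrho\ge\varrho(t_n)/2$ for $|t-t_n|\le R_n\varrho(t_n)/2$. Apply Proposition 10.1 on overlapping intervals. A subsequence of $\lambda(t_n+\varrho(t_n)\cdot)/\lambda(t_n)$ converges locally uniformly to a positive concave function on $\mathbb R$, which must be constant. But its logarithm has oscillation $\eta_2$ on $[-1,1]$, a contradiction.

By the claim and Proposition 10.1, every sequence $t_n\to0$ has a subsequence along which $\lambda(t_n\cdot)/\lambda(t_n)$ converges to a positive concave function $\mu$ on $(0,\infty)$. Such a function satisfies $\mu(2)\le2\mu(1)$. Hence
$$\limsup_{t\to0}\frac{\lambda(2t)}{\lambda(t)}\le2,$$
and iteration gives $\lambda(t)\ge t^{1+o(1)}$. Since also $\lambda(t)\le t$ for small $t$, the theorem follows. ∎
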